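\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}[example]{Remark}
\newtheorem{definition}[example]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\md}{{\rm d}}
\newcommand{\A}[1]{\langle#1\rangle}

\title{A note on the rigidity of $C^{1,\alpha}$ isometric immersions\\ in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Allendoerfer's rigidity theorem of 1939 remains valid below the class $C^2$. If a connected smooth submanifold of $\R^{n+k}$ of codimension $k$ has type number at least three, then each of its $C^{1,\alpha}$ isometric immersions into $\R^{n+k}$ with $\alpha>(k+1)/(k+2)$ is the restriction of a rigid motion. The same is true for Lipschitz isometric immersions in $W^{1+\alpha,k+2}$. Furthermore, the type number can be replaced by a weaker condition, which holds generically if $n\ge 2k+1$. No sign of the curvature is prescribed and no compactness is needed. Consequently, the Nash--Kuiper flexibility of such submanifolds ends at a H\"older exponent strictly below one. The proof recovers the second fundamental form, which is only a distribution, from the minors prescribed by the Gauss equation.
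\end{abstract}

\section{Introduction}

A central question in the theory of submanifolds is to what extent the shape of a submanifold is determined by its inner metric. Let $(M,g)$ be a smooth Riemannian manifold of dimension $n$. A map $u:M\to\R^{n+k}$ is an \emph{isometric immersion} of codimension $k$ if, in local coordinates,
\begin{align}\label{isometry}
\A{\partial_iu,\partial_lu}=g_{il},\qquad i,l=1,\dots,n .
\end{align}
A solution $\bar u$ is \emph{rigid} in a given class of maps if every solution of \eqref{isometry} in this class has the form $u=Q\bar u+b$ with $Q\in{\rm O}(n+k)$ and $b\in\R^{n+k}$.

For smooth maps, rigidity is usually derived from the Gauss equation. If $h^1,\dots,h^k$ are the components of the second fundamental form in an orthonormal normal frame, this equation expresses the curvature forms of $g$ as
\begin{align}\label{gauss-classical}
\Omega_{XY}=\sum_{a=1}^k h^a(X,\cdot)\wedge h^a(Y,\cdot).
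\end{align}
Thus, the metric prescribes certain sums of $2\times2$ minors of the $h^a$. The theorem of Beez and Killing states that a hypersurface is rigid if $h^1$ has rank at least three. Allendoerfer \cite{allendoerfer} extended it to every codimension. His hypothesis is that the \emph{type number} is at least three, i.e., that at each point there are tangent vectors $X_1,X_2,X_3$ for which the $3k$ covectors $h^a(X_i,\cdot)$ are linearly independent. We refer to \cite{chern,dajczer-tojeiro} for later proofs and to \cite{bbg} for the rigidity of generic smooth submanifolds.

Nothing of this survives in the class $C^1$. By the theorem of Nash and Kuiper \cite{nash,kuiper}, short immersions can be uniformly approximated by $C^1$ isometric ones as soon as $k\ge1$. It is therefore natural to ask whether the two regimes are separated by a H\"older exponent $\alpha_0\in(0,1)$, with rigidity in $C^{1,\alpha}$ for $\alpha>\alpha_0$. The value $1/2$ has been proposed by Gromov \cite{gromov}; see also \cite{delellis-inauen,inauen}.

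On the side of flexibility, results are available in all dimensions and codimensions. Locally, the Nash--Kuiper theorem holds for $\alpha<1/(1+n+n^2)$ \cite{cds}, and this exponent has been improved in \cite{chi,inauen}. Additional normal directions allow for larger exponents \cite{lewicka-li}. If $k$ is large compared with $n$, every $\alpha<1$ is reached \cite{kallen}, and for surfaces rigidity is already lost in $\R^4$; cf.\ the discussion in \cite{lewicka-li}.

Much less is known on the side of rigidity. Borisov \cite{borisov} proved that closed surfaces of positive curvature in $\R^3$ are rigid for $\alpha>2/3$, and a short proof was found by Conti, De Lellis and Sz\'ekelyhidi \cite{cds}. We refer to \cite{delellis-pakzad,lps,newell-n} for flat surfaces and for fractional Sobolev classes. In higher dimensions, Behr and Olbermann \cite{behr-olbermann} showed that closed hypersurfaces of even dimension with positive Pfaffian have bounded extrinsic curvature if $\alpha>n/(n+1)$. The arguments in positive curvature rest on the degree of the Gauss map and on convexity, and both tools are tied to hypersurfaces. To our knowledge, it has remained open whether a rigidity theorem holds in codimension $k\ge2$ for any $\alpha<1$.

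In this note, we answer this question affirmatively under the hypothesis of Allendoerfer, and in fact under a weaker one. The exponent we need is
\begin{align}\label{exponent}
\alpha>\frac{k+1}{k+2}.
\end{align}
It does not depend on $n$, and for $k=1$ it is the exponent of Borisov. We do not claim that it is optimal.

The difficulty is that the second fundamental form of a $C^{1,\alpha}$ map is merely a distribution. It is by now well understood that the Gauss equation can be given a meaning if $\alpha>1/2$. However, the classical proofs solve this quadratic equation point by point, which is impossible for distributions. What one needs is a \emph{linear} consequence of it with smooth coefficients. Such consequences exist: the wedge product of $h^a(X,\cdot)$ with $\Omega_{XY_1},\dots,\Omega_{XY_k}$ vanishes. Yet this identity involves $2k+1$ distributional factors, and the required regularity grows with their number. We avoid it by a descending induction which never uses more than $k+2$ factors.

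In Section~\ref{sec-gauss}, we derive the Gauss equation for rough immersions. We also show that they retain the information that there are only $k$ normal directions, in the sense that certain minors of order $k+1$ vanish. This is where the commutator estimate of \cite{cet,cds} enters, together with products of rough forms in the spirit of \cite{young,zust}.

In Section~\ref{sec-regularity}, we lower the order of these vanishing minors step by step. Each step trades one distributional factor for a smooth one. The algebraic ingredient is an intersection of the supports of curvature forms, an idea we take from the proof of Allendoerfer's theorem by Chern \cite{chern}. After $k$ steps a linear relation remains. Together with the Codazzi equation, it yields a closed first-order linear system, and so the immersion is smooth; cf.\ Proposition~\ref{prop-regularity}. The global consequences are drawn in Section~\ref{sec-rigidity}.

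\bigskip

\noindent In short, under condition \eqref{exponent} we
\begin{itemize}
\item prove that an isometric immersion of class $C^{1,\alpha}$, or a Lipschitz one of class $W^{1+\alpha,k+2}$, is smooth wherever the Gauss equation has a smooth nondegenerate solution, see Proposition~\ref{prop-regularity};
\item extend the theorems of Beez--Killing and Allendoerfer to these classes, see Proposition~\ref{prop-rigidity};
\item show that generic submanifolds are rigid in these classes, locally if $n\ge2k+1$ and globally if $n\ge 2k+2$, see Proposition~\ref{prop-generic}.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

Throughout, $k\ge1$ and $\alpha\in(0,1)$ satisfy \eqref{exponent}, and we abbreviate
\begin{align}\label{parameters}
N:=n+k,\qquad p:=k+2,\qquad\theta:=1-\alpha .
\end{align}
Then \eqref{exponent} reads $p\theta<1$. ``Smooth'' means $C^\infty$, and $\A{\cdot,\cdot}$ is the scalar product of $\R^N$. For $\R^N$-valued forms we write $\A{T\wedge S}:=\sum_{A=1}^NT^A\wedge S^A$. Repeated coordinate indices are summed, while sums over normal indices $a,b\in\{1,\dots,k\}$ are displayed. In local arguments, $B$ is an open ball whose closure lies in a chart, and $\|\cdot\|_q$ is the norm of $L^q(B)$. Constants $C$ do not depend on the index $j$ of a sequence.

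\bigskip

\noindent{\bf Rough isometric immersions.} We shall work in the following class.

\begin{definition}\label{def-class}
We write $u\in\mathcal{I}^\alpha(M;\R^N)$ if $u:M\to\R^N$ is locally Lipschitz, satisfies \eqref{isometry} almost everywhere, and every point has a chart in which
\begin{align}\label{nikolskii}
\|\nabla u(\cdot-z)-\nabla u\|_{L^{p}(B')}\le C|z|^\alpha
\end{align}
for some ball $B'$ around that point and all small $z\in\R^n$.
\end{definition}

This class contains all isometric immersions in $C^{1,\alpha}_{\rm loc}$ and all locally Lipschitz solutions of \eqref{isometry} in $W^{1+\alpha,k+2}_{\rm loc}$.

Let $\overline B\subset B'$. We denote by $u_j$, $j\ge0$, the convolution of $u$ with a standard mollifier at the scale $2^{-j}\varepsilon_0$, where $\varepsilon_0>0$ is small. Its induced metric is $g_j:=(\nabla u_j)^\top\nabla u_j$. The next lemma is the $L^p$ form of \cite[Proposition~1.6]{cds} and goes back to \cite{cet}.

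\begin{lemma}\label{lem-mollify}
We have $\|\nabla u_j\|_\infty\le C$, $\|\nabla^2u_j\|_p\le C2^{j\theta}$, and
\begin{align}
\|\nabla u_j-\nabla u\|_p+\|g_j-g\|_p&\le C2^{j(\theta-1)},\label{est-zero}\\
\|g_j-g\|_{p/2}+\|\nabla(g_j-g)\|_{p/2}&\le C2^{j(2\theta-1)}.\label{est-one}
\end{align}
\end{lemma}

\begin{proof}
All bounds except the one for $\nabla(g_j-g)$ are immediate from \eqref{isometry} and \eqref{nikolskii}. Let $f$ and $v$ be entries of $\nabla u$, let $\rho_\varepsilon$ be the mollifier, $f_\varepsilon:=f*\rho_\varepsilon$, and $\delta_zf:=f(\cdot-z)-f$. Since $\nabla\rho_\varepsilon$ has integral zero,
$$
\nabla\big[(fv)_\varepsilon-f_\varepsilon v_\varepsilon\big]=\int\nabla\rho_\varepsilon(z)\,\delta_zf\,\delta_zv\,\md z-(v_\varepsilon-v)\nabla f_\varepsilon-(f_\varepsilon-f)\nabla v_\varepsilon .
$$
By the H\"older inequality, the right-hand side is bounded by $C\varepsilon^{2\alpha-1}$ in $L^{p/2}(B)$. It remains to use \eqref{isometry} and $\|\nabla(g*\rho_\varepsilon-g)\|_\infty\le C\varepsilon$.
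\end{proof}

\noindent{\bf Products of rough forms.} Exterior products of differentials of H\"older functions can be defined in the spirit of Young's integral \cite{young}; see \cite{zust,brezis-nguyen,bouafia}. We need a variant of this construction which counts the rough factors, and we include its short proof. Here $p/0:=\infty$.

\begin{definition}\label{def-admissible}
Let $m\in\{0,\dots,p\}$. A sequence $\{T_j\}_{j\ge0}$ of smooth differential forms of a fixed degree on $\overline B$ is of \emph{order} $m$ if there are smooth forms $E_j$, $F_j$ with $T_{j+1}-T_j=E_j+\md F_j$ and
\begin{align}\label{admissible}
\|T_j\|_{p/m}+\|\md T_j\|_{p/m}\le C2^{jm\theta},\qquad\|E_j\|_{p/m}+\|F_j\|_{p/m}\le C2^{j(m\theta-1)}.
\end{align}
For forms of degree zero, $F_j$ is absent.
\end{definition}

As $m\theta<1$, such a sequence converges in the sense of distributions. Sequences of order $m$ form a vector space, which increases with $m$. If $\{T_j\}$ is of order $m$, then so is $\{\md T_j\}$. A constant sequence is of order $0$, and by Lemma~\ref{lem-mollify} the components of $\{\partial_iu_j\}$ are of order $1$.

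\begin{lemma}\label{lem-product}
Let $\{T_j\}$ and $\{S_j\}$ be of orders $m$ and $m'$, respectively, where $m+m'\le p$. Then the following holds:

\noindent (i) The sequence $\{T_j\wedge S_j\}$ is of order $m+m'$.

\noindent (ii) If $T_j\to0$ in distributions, then $T_j\wedge S_j\to0$ in distributions.
\end{lemma}

\begin{proof}
The first bound in \eqref{admissible} for $T_j\wedge S_j$ follows from the Leibniz rule and the H\"older inequality. Write $S_{j+1}-S_j=E_j'+\md F_j'$. With signs depending only on the degrees,
\begin{align*}
T_{j+1}\wedge S_{j+1}-T_j\wedge S_j={}&E_j\wedge S_{j+1}\pm F_j\wedge\md S_{j+1}+T_j\wedge E_j'\pm\md T_j\wedge F_j'\\
&+\md\big(F_j\wedge S_{j+1}\pm T_j\wedge F_j'\big).
\end{align*}
Each of the six products on the right is bounded by $C2^{j((m+m')\theta-1)}$ in $L^{p/(m+m')}(B)$. This shows (i).

If $T_j\to0$, then $T_j=\tilde E_j+\md\tilde F_j$ with $\tilde E_j:=-\sum_{i\ge j}E_i$ and $\tilde F_j:=-\sum_{i\ge j}F_i$. These forms again satisfy the second bound in \eqref{admissible}. In distributions,
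$$
T_j\wedge S_j=\tilde E_j\wedge S_j\pm\tilde F_j\wedge\md S_j+\md(\tilde F_j\wedge S_j).
$$
The three products have $L^1$ norm at most $C2^{j(p\theta-1)}$, which tends to zero.
\end{proof}

If $T_j\to T$ and $S_j\to S$ are as in the lemma, we put $T\wedge S:=\lim_jT_j\wedge S_j$. By (ii), this limit is unchanged if either sequence is replaced by another one of the same order with the same limit. In particular, if $T$ happens to be smooth, then $T\wedge S$ is the usual product of a smooth form and a distribution. The product is bilinear, associative and graded commutative \emph{as long as the total order does not exceed $p=k+2$}.

\bigskip

\noindent{\bf Exterior algebra.} Let $V$ be a real vector space of dimension $n$. A $2$-form $\omega\in\Lambda^2V^*$ of rank $2k$ belongs to $\Lambda^2W$ for a unique subspace $W\subset V^*$ of dimension $2k$, which is called its \emph{support}. By the linear Lefschetz theorem \cite[Proposition~1.2.30]{huybrechts}, multiplication by $\omega$ is injective on $\Lambda^rW$ for $r\le k-1$.

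\begin{lemma}\label{lem-lefschetz}
Let $\omega_1,\dots,\omega_r\in\Lambda^2V^*$ have rank $2k$ and supports $W_1,\dots,W_r$. If $T\in\Lambda^kV^*$ satisfies $T\wedge\omega_i=0$ for all $i$, then $T\in\Lambda^k(W_1\cap\dots\cap W_r)$.
\end{lemma}

\begin{proof}
Fix $i$ and a complement $W'$ of $W_i$. Then $\Lambda^kV^*=\bigoplus_s\Lambda^{k-s}W_i\otimes\Lambda^sW'$. Multiplication by $\omega_i$ preserves $s$ and is injective on the summands with $s\ge1$. Hence $T\in\Lambda^kW_i$, which means that the contraction of $T$ with each vector in the annihilator of $W_i$ is zero. These annihilators span the annihilator of $W_1\cap\dots\cap W_r$.
\end{proof}

We also recall Cartan's lemma: if $\sigma^1,\dots,\sigma^k\in V^*$ are linearly independent and $\varphi_1,\dots,\varphi_k\in V^*$ satisfy $\sum_a\varphi_a\wedge\sigma^a=0$, then each $\varphi_a$ lies in the span of the $\sigma^b$. Finally, a smooth field $\Phi$ of injective matrices has the smooth left inverse $(\Phi^\top\Phi)^{-1}\Phi^\top$. This is how we shall apply pointwise linear algebra to distributions.

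\section{The Gauss equation for rough immersions}\label{sec-gauss}

Let $u\in\mathcal{I}^\alpha(M;\R^N)$ and let $B$ be as in Lemma~\ref{lem-mollify}. We identify $X\in\R^n$ with a constant vector field in the chart. With $\Gamma^l_{iq}$ the Christoffel symbols of $g$, we define the smooth forms
$$
\Gamma^l_X:=X^i\Gamma^l_{iq}\,\md x^q,\qquad R^l_X:=\md\Gamma^l_X-\Gamma^i_X\wedge\Gamma^l_i,\qquad\Omega_{XY}:=-g_{lq}Y^qR^l_X .
$$
Here and below, a lower index $i$ stands for $X=\partial_i$. In terms of the curvature tensor, we have $\Omega_{XY}(Z,Z')=g(R(Z,Z')Y,X)$. Further, we set
\begin{align}\label{def-Pi}
e_X:=X^i\partial_iu,\qquad\Pi_X:=\md e_X-\Gamma^l_X\,e_l .
\end{align}
Thus, $\Pi_X$ is an $\R^N$-valued distributional $1$-form which depends linearly on $X$. If $u$ is smooth, it is the second fundamental form with $X$ inserted in the first slot.

Replacing $u$ by $u_j$ in \eqref{def-Pi}, but keeping the Christoffel symbols of $g$, we obtain $e_{X,j}$ and $\Pi_{X,j}$. The components of both sequences are of order $1$, and they converge to those of $e_X$ and $\Pi_X$. Products of up to $k+2$ components of the $\Pi_X$ are therefore defined.

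\begin{proposition}\label{prop-gauss}
For all $X,Y\in\R^n$ and all $A_0,\dots,A_k\in\{1,\dots,N\}$, the following identities hold in distributions on $B$:
\begin{align}
\md\Pi_X&=\Gamma^l_X\wedge\Pi_l-R^l_X\,e_l,\label{codazzi}\\
\A{\Pi_X\wedge\Pi_Y}&=\Omega_{XY},\label{gauss}\\
\Pi_X^{A_0}\wedge\dots\wedge\Pi_X^{A_k}&=0.\label{rank}
\end{align}
\end{proposition}

\begin{proof}
Differentiating the definition of $\Pi_{X,j}$ and inserting $\md e_{i,j}=\Pi_{i,j}+\Gamma^l_ie_{l,j}$, we get
\begin{align}\label{codazzi-j}
\md\Pi_{X,j}=\Gamma^l_X\wedge\Pi_{l,j}-R^l_X\,e_{l,j}.
\end{align}
This is linear in $u_j$, so \eqref{codazzi} follows in the limit.

Next, denote by $[iq,l]_g:=\frac12(\partial_ig_{ql}+\partial_qg_{il}-\partial_lg_{iq})$ the Christoffel symbols of the first kind. Since $\A{\partial_i\partial_qu_j,\partial_lu_j}=[iq,l]_{g_j}$, we have
$$
\A{\Pi_{i,j}(\partial_q),e_{l,j}}=[iq,l]_{g_j}-[iq,l]_g+\Gamma^s_{iq}(g-g_j)_{sl}.
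$$
Hence, by \eqref{est-one}, the $1$-forms $\tau_{XY,j}:=\A{\Pi_{X,j},e_{Y,j}}$ satisfy
\begin{align}\label{tangential}
\|\tau_{XY,j}\|_{p/2}\le C2^{j(2\theta-1)}\to0 .
\end{align}
On the other hand, \eqref{codazzi-j} gives
$$
\md\tau_{XY,j}=\Gamma^l_X\wedge\tau_{lY,j}-R^l_X\,g_j(\partial_l,Y)-\A{\Pi_{X,j}\wedge\Pi_{Y,j}}-\tau_{Xl,j}\wedge\Gamma^l_Y .
$$
Letting $j\to\infty$ and using \eqref{est-zero} and \eqref{tangential}, we arrive at \eqref{gauss}.

For \eqref{rank}, we claim that at every point of $B$ and for all $v_0,\dots,v_k\in\R^N$ of length at most $L$
\begin{align}\label{pointwise}
|v_0\wedge\dots\wedge v_k|\le C\Big(|g_j-g|\,L^{k+1}+\max_{s,l}|\A{v_s,e_{l,j}}|\,L^k\Big).
\end{align}
Choose $\delta>0$ such that $g_j$ is uniformly positive definite at points where $|g_j-g|<\delta$. At the other points \eqref{pointwise} is trivial. If $|g_j-g|<\delta$, then $e_{1,j},\dots,e_{n,j}$ span a space of dimension $n$, and the orthogonal projection of $v_s$ onto it has length at most $C\max_l|\A{v_s,e_{l,j}}|$. The remaining parts of $v_0,\dots,v_k$ lie in a space of dimension $k$, so their exterior product vanishes. Expanding $v_0\wedge\dots\wedge v_k$ proves the claim.

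The value of $\Pi_{X,j}^{A_0}\wedge\dots\wedge\Pi_{X,j}^{A_k}$ on coordinate vectors $Z_0,\dots,Z_k$ is, up to sign, either zero or a component of $v_0\wedge\dots\wedge v_k$ with $v_s:=\Pi_{X,j}(Z_s)$. Therefore, \eqref{pointwise}, \eqref{est-zero}, \eqref{tangential} and the H\"older inequality yield
$$
\|\Pi_{X,j}^{A_0}\wedge\dots\wedge\Pi_{X,j}^{A_k}\|_1\le C\big(2^{j(\theta-1)}2^{j(k+1)\theta}+2^{j(2\theta-1)}2^{jk\theta}\big)=2C\,2^{j(p\theta-1)}\to0 .\qedhere
$$
\end{proof}

\begin{remark}
We did not choose a normal frame for $u$. Such a frame would be rough and would count as an additional factor in every product. The codimension is recorded by \eqref{rank} instead.
\end{remark}

\section{Regularity under a nondegeneracy condition}\label{sec-regularity}

Let $h=(h^1,\dots,h^k)$ be a $k$-tuple of symmetric bilinear forms on an $n$-dimensional vector space $V$. For $X\in V$ we put
$$
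\sigma^a_X:=h^a(X,\cdot),\qquad S_X:={\rm span}\{\sigma^1_X,\dots,\sigma^k_X\}\subset V^*,\qquad\Theta_X:=\sigma^1_X\wedge\dots\wedge\sigma^k_X .
$$

\begin{definition}\label{def-nondegenerate}
A pair $(X,Y)$ is \emph{regular} if $\dim(S_X+S_Y)=2k$. A vector $X$ is \emph{good} if there are $Y_1,\dots,Y_r\in V$ such that all pairs $(X,Y_i)$ are regular and
\begin{align}\label{intersection}
\bigcap_{i=1}^r(S_X+S_{Y_i})=S_X .
\end{align}
We call $h$ \emph{nondegenerate} if a good vector exists.
\end{definition}

This notion depends only on the span of $h^1,\dots,h^k$. If the type number is at least three, then $h$ is nondegenerate, with $r=2$. For $k=1$, nondegeneracy means that $h^1$ has rank at least three. For $k\ge2$ it is weaker than the hypothesis of Allendoerfer. Indeed, the latter forces $n\ge3k$, whereas nondegenerate tuples exist as soon as $n\ge2k+1$; see Example~\ref{ex-quadric}.

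\begin{lemma}\label{lem-open}
For fixed $r$, the set of all $(h,X,Y_1,\dots,Y_r)$ with the properties in Definition~\ref{def-nondegenerate} is Zariski open. If $h$ is nondegenerate, then the good vectors are open and dense in $V$, and the regular pairs are open and dense in $V\times V$.
\end{lemma}

\begin{proof}
The pair $(X,Y)$ is regular if and only if $\Theta_X\wedge\Theta_Y\ne0$. In this case $S_X+S_Y$ is the kernel of $\varphi\mapsto\varphi\wedge\Theta_X\wedge\Theta_Y$ on $V^*$. The intersection in \eqref{intersection} always contains $S_X$. Thus, for regular pairs, \eqref{intersection} says that $\varphi\mapsto(\varphi\wedge\Theta_X\wedge\Theta_{Y_i})_{i=1}^r$ has rank at least $n-k$. All these conditions are Zariski open. The second assertion follows because a nonempty Zariski open subset of a real vector space is open and dense, and so is its image under a linear projection.
\end{proof}

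We can now state the local result. Notice that $h$ is not required to satisfy the Codazzi equation, and that no smooth immersion is assumed to exist.

\begin{proposition}\label{prop-regularity}
Let $x_0\in M$. Suppose that there are smooth symmetric $2$-tensor fields $h^1,\dots,h^k$ near $x_0$ and signs $\kappa_1,\dots,\kappa_k\in\{-1,1\}$ such that $h(x_0)$ is nondegenerate and, near $x_0$,
\begin{align}\label{factorization}
\Omega_{XY}=\sum_{a=1}^k\kappa_a\,\sigma^a_X\wedge\sigma^a_Y\qquad\text{for all }X,Y .
\end{align}
Let \eqref{exponent} hold and let $u\in\mathcal{I}^\alpha(M;\R^{n+k})$. Then the following holds:

\noindent (i) The map $u$ is smooth near $x_0$.

\noindent (ii) All $\kappa_a$ equal $1$, and $h^1,\dots,h^k$ are the components of the second fundamental form of $u$ in an orthonormal normal frame near $x_0$.

\noindent (iii) If $\bar u$ is another isometric immersion of this class, defined near $x_0$, then $u=Q\bar u+b$ near $x_0$ for some $Q\in{\rm O}(n+k)$ and $b\in\R^{n+k}$.
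\end{proposition}

The main step is the following lemma, which turns the nonlinear identities \eqref{gauss} and \eqref{rank} into a linear one.

\begin{lemma}\label{lem-descent}
In the setting of Proposition~\ref{prop-regularity}, let $X$ be good for $h(x_0)$. If the ball $B$ around $x_0$ is small enough, then there are $\R^N$-valued distributions $\xi^X_1,\dots,\xi^X_k$ on $B$ such that $\Pi_X=\sum_a\xi^X_a\sigma^a_X$.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_r$ be as in Definition~\ref{def-nondegenerate}. By Lemma~\ref{lem-open} we may assume that they have the required properties at every point of $\overline B$. We write $\sigma^a:=\sigma^a_X$ and complete $\sigma^1,\dots,\sigma^k$ to a smooth coframe on $\overline B$.

We first claim that every distributional $k$-form $T$ on $B$ satisfies
\begin{align}\label{division}
T\wedge\Omega_{XY_i}=0\ \text{ for } i=1,\dots,r\qquad\Longrightarrow\qquad T\wedge\sigma^a=0\ \text{ for } a=1,\dots,k .
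\end{align}
By \eqref{factorization}, the form $\Omega_{XY_i}$ has rank $2k$ and support $S_X+S_{Y_i}$, and $\Theta_X\wedge\Omega_{XY_i}=0$. Hence, by Lemma~\ref{lem-lefschetz} and \eqref{intersection}, at each point the linear map $T\mapsto(T\wedge\Omega_{XY_i})_{i=1}^r$ on $k$-covectors has the kernel $\R\Theta_X$. It is thus injective on the span of the other monomials of degree $k$ in our coframe, and there it has a smooth left inverse. Consequently, a distributional solution $T$ is the product of $\Theta_X$ and a scalar distribution. This proves \eqref{division}.

We now show, for $m=k+1,k,\dots,1$, that
\begin{align}\label{induction}
\Pi_X^{A_1}\wedge\dots\wedge\Pi_X^{A_m}\wedge\sigma^{a_1}\wedge\dots\wedge\sigma^{a_{k+1-m}}=0\qquad\text{for all choices of the indices.}
\end{align}
For $m=k+1$ this is \eqref{rank}. Assume \eqref{induction} for some $m\ge2$, and consider the $k$-form
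$$
T:=\Pi_X^{A_1}\wedge\dots\wedge\Pi_X^{A_{m-1}}\wedge\sigma^{a_1}\wedge\dots\wedge\sigma^{a_{k+1-m}} .
$$
It is the limit of the sequence $\{T_j\}$ of order $m-1$ obtained by replacing $\Pi_X$ with $\Pi_{X,j}$. Let $Y\in\R^n$. We pass to the limit in the identity
\begin{align}\label{associativity}
T_j\wedge\A{\Pi_{X,j}\wedge\Pi_{Y,j}}=\sum_{A=1}^N\big(T_j\wedge\Pi^A_{X,j}\big)\wedge\Pi^A_{Y,j},
\end{align}
whose total order is $m+1\le k+2$. By \eqref{gauss}, the sequence $\A{\Pi_{X,j}\wedge\Pi_{Y,j}}-\Omega_{XY}$, which is of order $2$, tends to zero. So Lemma~\ref{lem-product}(ii) shows that the left-hand side of \eqref{associativity} tends to $T\wedge\Omega_{XY}$. By \eqref{induction}, each sequence $T_j\wedge\Pi^A_{X,j}$, which is of order $m$, tends to zero. By the same lemma, so does the right-hand side. Therefore $T\wedge\Omega_{XY}=0$ for every $Y$, and \eqref{division} gives $T\wedge\sigma^a=0$ for every $a$. This is \eqref{induction} for $m-1$.

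For $m=1$ we obtain $\Pi_X\wedge\Theta_X=0$. Expanding $\Pi_X$ in the coframe finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-regularity}]
We use a chart at $x_0$ in which \eqref{nikolskii} holds. By Lemma~\ref{lem-open}, there is a basis $X_1,\dots,X_n$ of $\R^n$ such that, for $h(x_0)$, all vectors $X_i$ and $X_1+X_i$ are good and the pairs $(X_1,X_i)$, $i\ge2$, are regular. Indeed, these are finitely many open and dense conditions on the basis. We take $B$ so small that they hold on $\overline B$ and that Lemma~\ref{lem-descent} applies to all these vectors.

Since $\Pi_X$ and $\sigma^a_X$ are linear in $X$, we have for $i\ge2$
$$
\sum_a\xi_a^{X_1}\sigma^a_{X_1}+\sum_a\xi_a^{X_i}\sigma^a_{X_i}=\sum_a\xi_a^{X_1+X_i}\big(\sigma^a_{X_1}+\sigma^a_{X_i}\big).
$$
The $2k$ smooth forms $\sigma^a_{X_1},\sigma^a_{X_i}$ are pointwise independent, so $\xi_a^{X_1}=\xi_a^{X_1+X_i}=\xi_a^{X_i}$. Calling this distribution $\xi_a$, we find that
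\begin{align}\label{linear}
\Pi_X=\sum_a\xi_a\,\sigma^a_X\qquad\text{for all }X\in\R^n .
\end{align}
Inserting \eqref{linear} into \eqref{codazzi} yields
\begin{align}\label{codazzi-xi}
\sum_a\md\xi_a\wedge\sigma^a_X=\sum_a\xi_a\big(\Gamma^l_X\wedge\sigma^a_l-\md\sigma^a_X\big)-R^l_X\,e_l .
\end{align}
At each point, the map which sends covectors $\varphi_1,\dots,\varphi_k$ to the pair
$$
\Big(\sum_a\varphi_a\wedge\sigma^a_{X_1},\ \sum_a\varphi_a\wedge\sigma^a_{X_2}\Big)
$$
is injective. Namely, if both sums vanish, then $\varphi_a\in S_{X_1}\cap S_{X_2}=\{0\}$ by Cartan's lemma. Using a smooth left inverse, we can thus solve \eqref{codazzi-xi} for the $\md\xi_a$. Moreover, $\md e_i=\Gamma^l_ie_l+\sum_a\xi_a\sigma^a_i$ by \eqref{def-Pi} and \eqref{linear}. Altogether, the $N\times N$ matrix $\Psi$ with columns $e_1,\dots,e_n,\xi_1,\dots,\xi_k$ satisfies
\begin{align}\label{pfaff}
\md\Psi=\Psi\Lambda\qquad\text{in distributions on }B,
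\end{align}
where $\Lambda$ is a matrix of smooth $1$-forms constructed from $g$ and $h$ alone.

Locally, every distribution belongs to some Sobolev space $H^s$, $s\in\R$. If $\Psi\in H^s_{\rm loc}$, then $\Psi\in H^{s+1}_{\rm loc}$ by \eqref{pfaff}. Hence $\Psi$ is smooth, and so is $u$. This proves (i).

Now \eqref{linear} is the classical second fundamental form of $u$. It takes values in the normal space and the $\sigma^a_{X_1}$ are independent, so the $\xi_a$ are normal. Comparing \eqref{gauss} with \eqref{factorization}, we get
$$
\sum_{a,b}\A{\xi_a,\xi_b}\,\sigma^a_{X_1}\wedge\sigma^b_{X_2}=\sum_a\kappa_a\,\sigma^a_{X_1}\wedge\sigma^a_{X_2}.
$$
As $(X_1,X_2)$ is regular, this means that $\A{\xi_a,\xi_b}=\kappa_a\delta_{ab}$. Thus $\kappa_a=1$, and (ii) follows.

Finally, $\bar u$ is smooth near $x_0$ by (i). We may therefore treat it in the same chart and, after shrinking $B$, obtain a solution $\bar\Psi$ of the same system \eqref{pfaff}. By (ii), the columns of $\Psi(x_0)$ and of $\bar\Psi(x_0)$ have the same Gram matrix. So $\Psi(x_0)=Q\bar\Psi(x_0)$ for some $Q\in{\rm O}(N)$. Along each ray from $x_0$, the difference $\Psi-Q\bar\Psi$ solves a linear ordinary differential equation with zero initial value, and hence it vanishes. In particular, $\nabla u=Q\nabla\bar u$ on $B$, which gives (iii).
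\end{proof}

\begin{remark}
The induction is the only part of Section~\ref{sec-regularity} in which two distributions are multiplied. Its first step, $m=k+1$, uses all $k+2$ factors allowed by \eqref{exponent}. The argument for \eqref{rank} requires the same exponent.
\end{remark}

\section{Rigidity}\label{sec-rigidity}

We call a smooth immersion $\bar u:M\to\R^{n+k}$ nondegenerate at $x$ if the components of its second fundamental form at $x$ are nondegenerate in the sense of Definition~\ref{def-nondegenerate}. This does not depend on the normal frame, and it is an open condition on $x$. The following is our main result.

\begin{proposition}\label{prop-rigidity}
Let $\bar u:M\to\R^{n+k}$ be a smooth isometric immersion of $(M,g)$. Assume that the set $M_0$ of points where $\bar u$ is nondegenerate is connected and dense in $M$. This is the case, in particular, if $M$ is connected and the type number of $\bar u$ is at least three everywhere. Let $\alpha>(k+1)/(k+2)$. Then every $u\in\mathcal{I}^\alpha(M;\R^{n+k})$, and so every $C^{1,\alpha}$ isometric immersion of $(M,g)$ into $\R^{n+k}$, has the form
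$$
u=Q\bar u+b,\qquad Q\in{\rm O}(n+k),\quad b\in\R^{n+k}.
$$
\end{proposition}

\begin{proof}
Let $x_0\in M_0$. By \eqref{gauss-classical}, the components of the second fundamental form of $\bar u$ in a smooth local orthonormal normal frame satisfy \eqref{factorization} with $\kappa_a=1$. Hence Proposition~\ref{prop-regularity}(iii) gives $u=Q\bar u+b$ near $x_0$. Nondegeneracy implies that $h^1,\dots,h^k$ are linearly independent, so the first and second derivatives of $\bar u$ at $x_0$ span $\R^{n+k}$. Consequently, $Q$ and $b$ are uniquely determined by the germ of $u$ at $x_0$. They are thus locally constant on $M_0$, and hence constant. The identity extends to $M$ by continuity.
\end{proof}

\begin{remark}
(i) Some nondegeneracy is necessary, since pieces of affine subspaces can be bent smoothly.

\noindent (ii) For $\alpha<1/(1+n+n^2)$, a small neighborhood of any point has noncongruent $C^{1,\alpha}$ isometric immersions by \cite{cds}. Thus, for such a neighborhood of a nondegenerate point, the infimum $\alpha_0$ of the exponents for which rigidity holds satisfies
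$$
0<\frac1{1+n+n^2}\le\alpha_0\le\frac{k+1}{k+2}<1 .
$$

\noindent (iii) Let $M$ be compact, let $\bar u$ and $\alpha$ be as in Proposition~\ref{prop-rigidity}, and let $\{v_j\}$ be bounded in $C^{1,\alpha}(M;\R^{n+k})$ with induced metrics converging uniformly to $g$. Then the $C^1$ distance from $v_j$ to the set of rigid motions of $\bar u$ tends to zero. This follows from the proposition and the Arzel\`a--Ascoli theorem.
\end{remark}

\begin{example}
The product of spheres $\mathbb S^{n_1}\times\dots\times\mathbb S^{n_k}\subset\R^{n_1+1}\times\dots\times\R^{n_k+1}$ has type number at least three if all $n_a\ge3$, because $h^a$ is the metric of the $a$-th factor. Hence each connected open subset of it is rigid for $\alpha>(k+1)/(k+2)$. For instance, this applies to $\mathbb S^3\times\mathbb S^3\subset\R^8$ with $\alpha>3/4$. The same exponent $3/4$ works for connected complex hypersurfaces of $\mathbb C^{d+1}$ whose second fundamental form has complex rank at least three everywhere.

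In contrast, a product of $k$ hyperbolic spaces of dimensions at least three satisfies \eqref{factorization} with all $\kappa_a=-1$. By Proposition~\ref{prop-regularity}(ii), no nonempty open subset of it has a $C^{1,\alpha}$ isometric immersion of codimension $k$ with $\alpha>(k+1)/(k+2)$.
\end{example}

The next example lies outside the range of Allendoerfer's theorem if $k\ge2$.

\begin{example}\label{ex-quadric}
Let $n=2k+1$, write points of $\R^n$ as $(x,y)\in\R^k\times\R^{k+1}$, and let
$$
h^a:=\md x_a^2+\md y_a^2-\md y_{k+1}^2,\qquad a=1,\dots,k .
$$
This is the second fundamental form at the origin of the graph of the map with components $\frac12(x_a^2+y_a^2-y_{k+1}^2)$. For $X:=((1,\dots,1),0)$ we have $S_X={\rm span}\{\md x_1,\dots,\md x_k\}$. Let $Y:=(0,\eta)$, where all entries of $\eta$ are nonzero. Then $\sigma^a_Y=\eta_a\,\md y_a-\eta_{k+1}\,\md y_{k+1}$. So the pair $(X,Y)$ is regular, and the annihilator of $S_X+S_Y$ is spanned by $(0,(1/\eta_1,\dots,1/\eta_{k+1}))$. For $k+1$ suitable choices of $\eta$, these vectors span $\{0\}\times\R^{k+1}$, which is the annihilator of $S_X$. Hence \eqref{intersection} holds and $h$ is nondegenerate.
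\end{example}

This example suffices to show that our hypothesis is generic. For the facts on real algebraic sets used below we refer to \cite[Chapter~2]{bcr}.

\begin{proposition}\label{prop-generic}
Let $\alpha>(k+1)/(k+2)$. Then the following holds:

\noindent (i) If $n\ge2k+1$, the degenerate $k$-tuples of symmetric bilinear forms on $\R^n$ form a proper algebraic subset $\Sigma$. If the second fundamental form of a smooth immersion into $\R^{n+k}$ at $x_0$ lies outside $\Sigma$, then every sufficiently small connected neighborhood of $x_0$ is rigid in $\mathcal{I}^\alpha$.

\noindent (ii) If $n\ge2k+2$ and $M$ is a connected $n$-manifold, then the smooth immersions $M\to\R^{n+k}$ which are rigid in $\mathcal{I}^\alpha$, for their induced metric, form a residual subset of the space of all immersions with the Whitney $C^\infty$ topology.
\end{proposition}

\begin{proof}
We first observe that $h$ is nondegenerate if its restriction to a subspace $U\subset\R^n$ is. Let $X,Y_1,\dots,Y_r\in U$ be as in Definition~\ref{def-nondegenerate} for $h|_U$. The restriction of covectors to $U$ maps $S_X+S_{Y_i}$ onto a space of dimension $2k$. So $(X,Y_i)$ is regular for $h$, and the restriction is injective on $S_X+S_{Y_i}$. It maps $\bigcap_i(S_X+S_{Y_i})$ into a space of dimension $k$, which gives \eqref{intersection}.

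By Lemma~\ref{lem-open}, the complement of $\Sigma$ is a union of Zariski open sets. It is nonempty by Example~\ref{ex-quadric} and the observation above. Now (i) follows from Proposition~\ref{prop-rigidity}.

Let $n\ge2k+2$. We claim that $\Sigma$ has codimension at least two. Otherwise, it has an irreducible component of codimension one, whose ideal is generated by a nonconstant polynomial $P$. Let $\varphi$ be a nonzero covector and $U:=\ker\varphi$. By (i) in dimension $n-1$ and the observation, some nonzero polynomial which depends only on $h|_U$ vanishes on $\Sigma$. It is divisible by $P$, so $P$ depends only on $h|_U$ as well. Thus $P$ does not change if a multiple of $\varphi\otimes\varphi$ is added to one of the $h^a$. Since the forms $\varphi\otimes\varphi$ span all symmetric bilinear forms, $P$ is constant, which is a contradiction.

In a chart, the degenerate $2$-jets of immersions form a semialgebraic set. For a fixed $1$-jet, the second fundamental form is a surjective linear function of the second derivatives. So this set has codimension at least two, and it is a finite union of smooth submanifolds of codimension at least two. We apply Thom's jet transversality theorem \cite[Chapter~II, Theorem~4.9]{gg} to these submanifolds in a countable atlas. It follows that, for a residual set of immersions, the closed set $M\setminus M_0$ is a countable union of submanifolds of codimension at least two. It then has zero $(n-1)$-dimensional Hausdorff measure, so $M_0$ is dense and connected. Proposition~\ref{prop-rigidity} applies.
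\end{proof}

\noindent{\bf Open problem.} Can \eqref{exponent} be replaced by a condition independent of $k$, such as $\alpha>2/3$ or $\alpha>1/2$? The Gauss equation \eqref{gauss} is available for $C^{1,\alpha}$ immersions whenever $\alpha>1/2$. Our use of the codimension, however, goes through products of $k+2$ factors, and we do not know how to avoid them.

\begin{thebibliography}{99}

\bibitem{allendoerfer} C.B. Allendoerfer: Rigidity for spaces of class greater than one. \emph{Amer. J. Math.} {\bf 61} (1939), 633--644.

\bibitem{behr-olbermann} S. Behr, H. Olbermann: Extrinsic curvature of codimension one isometric immersions with H\"older continuous derivatives. Preprint, 2016.

\bibitem{bbg} E. Berger, R. Bryant, P. Griffiths: The Gauss equations and rigidity of isometric embeddings. \emph{Duke Math. J.} {\bf 50} (1983), 803--892.

\bibitem{bcr} J. Bochnak, M. Coste, M.-F. Roy: \emph{Real Algebraic Geometry.} Springer, Berlin, 1998.

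\bibitem{borisov} Yu.F. Borisov: The parallel translation on a smooth surface I--IV. \emph{Vestnik Leningrad. Univ.} {\bf 13} (1958) and {\bf 14} (1959).

\bibitem{bouafia} P. Bouafia: On the exterior product of H\"older differential forms. Preprint, 2024.

\bibitem{brezis-nguyen} H. Brezis, H.-M. Nguyen: The Jacobian determinant revisited. \emph{Invent. Math.} {\bf 185} (2011), 17--54.

\bibitem{chi} W. Cao, J. Hirsch, D. Inauen: A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent. Preprint, 2025.

\bibitem{chern} S.-S. Chern: On a theorem of algebra and its geometrical application. \emph{J. Indian Math. Soc.} {\bf 8} (1944), 29--36.

\bibitem{cet} P. Constantin, W. E, E.S. Titi: Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} {\bf 165} (1994), 207--209.

\bibitem{cds} S. Conti, C. De Lellis, L. Sz\'ekelyhidi Jr.: $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In: \emph{Nonlinear Partial Differential Equations}, Abel Symp. {\bf 7}, Springer, 2012, 83--116.

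\bibitem{dajczer-tojeiro} M. Dajczer, R. Tojeiro: \emph{Submanifold Theory. Beyond an Introduction.} Springer, New York, 2019.

\bibitem{delellis-inauen} C. De Lellis, D. Inauen: $C^{1,\alpha}$ isometric embeddings of polar caps. \emph{Adv. Math.} {\bf 363} (2020), 106996.

\bibitem{delellis-pakzad} C. De Lellis, M.R. Pakzad: The geometry of $C^{1,\alpha}$ flat isometric immersions. \emph{Proc. Roy. Soc. Edinburgh Sect. A} (2024).

\bibitem{gg} M. Golubitsky, V. Guillemin: \emph{Stable Mappings and Their Singularities.} Springer, New York, 1973.

\bibitem{gromov} M. Gromov: Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull. Amer. Math. Soc.} {\bf 54} (2017), 173--245.

\bibitem{huybrechts} D. Huybrechts: \emph{Complex Geometry. An Introduction.} Springer, Berlin, 2005.

\bibitem{inauen} D. Inauen: Flexibility of codimension one $C^{1,\theta}$ isometric immersions. Preprint arXiv:2603.08382, 2026.

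\bibitem{kallen} A. K\"all\'en: Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} {\bf 16} (1978), 29--50.

\bibitem{kuiper} N.H. Kuiper: On $C^1$-isometric imbeddings I, II. \emph{Indag. Math.} {\bf 17} (1955), 545--556, 683--689.

\bibitem{lewicka-li} M. Lewicka, H. Li: Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films. Preprint arXiv:2607.15838, 2026.

\bibitem{lps} S. Li, M.R. Pakzad, A. Schikorra: Fractional Sobolev isometric immersions of planar domains. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (2024).

\bibitem{nash} J. Nash: $C^1$ isometric imbeddings. \emph{Ann. of Math.} {\bf 60} (1954), 383--396.

\bibitem{newell-n} I. Newell, L. Nguyen: Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity. Preprint arXiv:2607.02412, 2026.

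\bibitem{young} L.C. Young: An inequality of the H\"older type, connected with Stieltjes integration. \emph{Acta Math.} {\bf 67} (1936), 251--282.

\bibitem{zust} R. Z\"ust: Integration of H\"older forms and currents in snowflake spaces. \emph{Calc. Var. Partial Differential Equations} {\bf 40} (2011), 99--124.

\end{thebibliography}

\end{document}
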